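\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,bm}
\allowdisplaybreaks
\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[From Boltzmann to Maxwell--Stefan]{Global derivation of Maxwell--Stefan systems from the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maxwell--Stefan systems are derived from the multispecies Boltzmann equation in three space dimensions, globally in time and for arbitrary initial compositions, which may be discontinuous and in which species may be absent. Renormalized solutions are shown to converge in the diffusive scaling to weak solutions in two situations. In the first one, the masses are arbitrary, the collision kernels range from Maxwellian molecules to hard spheres, and the gas is coupled to a heat bath whose strength vanishes in the limit. In the second one, the mixture is closed, the species differ only through exchange collisions, and the limit is the incompressible Navier--Stokes--Maxwell--Stefan system. Maxwellian molecules lead to constant diffusion coefficients, and every positive symmetric choice of these coefficients occurs. The main difficulty is that the entropy does not bound the total flux. It is overcome by separating the relative fluxes from the total flux and by a quantitative estimate of the pressure.
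\end{abstract}

\keywords{Maxwell--Stefan systems, multispecies Boltzmann equation, renormalized solutions, diffusion limit, weak-strong uniqueness.}
\subjclass[2020]{35Q20, 35K51, 76P05, 76R50.}
\maketitle

\section{Introduction}

In the Maxwell--Stefan model of a gas mixture, the gradient of each partial pressure is balanced by friction with the other species. The model has local strong solutions \cite{Bot11,HMPW17} and global weak solutions \cite{JuSt13}, and Huo, J\"ungel, and Tzavaras \cite{HJT22} proved that the two agree as long as the former exist. Global strong solutions for large data were recently found for additive friction coefficients and for three species \cite{Bot26a,Bot26b}, while for general mixtures the global theory rests on weak solutions. The equations originate in kinetic theory, but the published rigorous derivations from the Boltzmann equation that we know of concern smooth solutions close to equilibrium. In this paper, we obtain the global weak solutions as limits of solutions to the Boltzmann equation, without assuming that the composition is smooth, positive, or close to a constant.

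\subsection{Setting}

Let $\Omega=\R^3/\mathbb Z^3$. The Maxwell--Stefan system for the volume fractions $\bm c=(c_1,\ldots,c_n)$ and the partial velocities $u_i$ is
\begin{equation}\label{1.ms}
 \pa_tc_i+\diver(c_iu_i)=0,\quad
 \na c_i=-\sum_{j\ne i}\frac{c_ic_j}{D_{ij}}(u_i-u_j),\quad
 \sum_{i=1}^nc_iu_i=0,\quad\sum_{i=1}^nc_i=1,
\end{equation}
with $D_{ij}=D_{ji}>0$. Its entropy is $H(\bm c)=\sum_i\int_\Omega c_i(\log c_i-1)dx$. Following \cite{HJT22}, we introduce the symmetric matrix $A(\bm c)$ with
$$
 y^TA(\bm c)y=\frac12\sum_{i\ne j}\frac{(\sqrt{c_j}y_i-\sqrt{c_i}y_j)^2}{D_{ij}},\quad y\in\R^n.
$$
It is positive definite on $L=\{z\in\R^n:\sqrt{\bm c}\cdot z=0\}$ and vanishes on $L^\perp$. Its Bott--Duffin inverse $A^{BD}(\bm c)$ inverts it on $L$ and vanishes on $L^\perp$. The force-flux relations in \eqref{1.ms} then read $\sqrt{c_i}u_i=-2\sum_jA^{BD}_{ij}(\bm c)\na\sqrt{c_j}$.

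On the kinetic level, the species with molecular mass $m_i$ has the distribution function $F_i(t,x,v)$, $v\in\R^3$. In the diffusive scaling with Knudsen number $\eps$, it solves
\begin{equation}\label{1.boltz}
 \eps\pa_tF_i+v\cdot\na F_i=\frac1\eps\sum_{j=1}^nQ_{ij}(F_i,F_j)+\frac{\sigma}{\eps m_i}(c_iM_i-F_i),\quad F_i(0)=F_i^0.
\end{equation}
Here $M_i(v)=(m_i/2\pi)^{3/2}e^{-m_i|v|^2/2}$, and the densities and fluxes are
$$
 c_i=\int_{\R^3}F_idv,\quad J_i=\frac1\eps\int_{\R^3}vF_idv,\quad p=\sum_{i=1}^nc_i,\quad J=\sum_{i=1}^nJ_i.
$$
The collision operators are
\begin{align*}
 &Q_{ij}(F_i,F_j)(v)=\int_{\R^3}\int_{S^2}\mathcal B_{ij}\big(F_i(v')F_j(v_*')-F_i(v)F_j(v_*)\big)d\omega dv_*,\\
 &v'=\frac{m_iv+m_jv_*+m_j|v-v_*|\omega}{m_i+m_j},\quad
 v_*'=\frac{m_iv+m_jv_*-m_i|v-v_*|\omega}{m_i+m_j}.
\end{align*}
The last term in \eqref{1.boltz} describes scattering by a background at rest and at unit temperature, in the spirit of the dusty-gas model \cite{MaMa83}. We call it the heat bath. The number $\sigma\ge0$ compares its collision frequency with that of the gas, and the factor $1/m_i$ means that it exerts the same drag on all molecules. We will have $\sigma\to0$ or $\sigma=0$, so the bath does not appear in the limit.

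System \eqref{1.ms} was derived formally from the Boltzmann equation in \cite{BGP17,BGS15}, under the postulate that the temperature is uniform and the total flux vanishes. Rigorous perturbative results are due to Bondesan and Briant \cite{BoBr21} and to Briant and Grec \cite{BrGr23}. A special one-dimensional case was obtained from interacting Brownian motions by Seo \cite{Seo18}. For a general closed mixture, the postulate is not preserved: according to formal expansions, concentration gradients of order one create heat fluxes and stresses that act at leading order \cite{KGF76,TaAo01}. A derivation of \eqref{1.ms} therefore needs a mechanism that suppresses these effects. We treat two of them, a vanishing heat bath and a symmetry of the kernels.

Global limit theorems for the renormalized solutions of DiPerna and Lions \cite{DiLi89} are known for small fluctuations around a fixed Maxwellian, where they lead to the Navier--Stokes equations \cite{BGL93,GoSR04,LeMa10,LiMa01}, and for linear collision operators \cite{MaTa07}. In our problem, the fluctuations are of order one, and the diffusion matrix is produced by the quadratic collision operator.

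\subsection{Definitions and assumptions}

We work under the following hypotheses.
\begin{enumerate}
\item[(A1)] Species: $n\ge2$ and $m_1,\ldots,m_n>0$.
\item[(A2)] Kernels: $\mathcal B_{ij}=|v-v_*|^\gamma b_{ij}(\cos\vartheta)$, where $0\le\gamma\le1$, $\cos\vartheta=\omega\cdot(v-v_*)/|v-v_*|$, and the functions $b_{ij}=b_{ji}$ are bounded from above and below by positive constants.
\item[(A3)] Initial data: $F_i^0=F_i^{\eps,0}\ge0$, the densities $c_i^{\eps,0}$ converge weakly in $L^1(\Omega)$ to $c_i^0$, and $\sup_\eps\mathcal H(F^{\eps,0})<\infty$, where
$$
 \mathcal H(F)=\sum_{i=1}^n\int_\Omega\int_{\R^3}\Big(F_i\log\frac{F_i}{M_i}-F_i+M_i\Big)dvdx.
$$
\end{enumerate}
The case $\gamma=0$ corresponds to Maxwellian molecules with cutoff, and $\gamma=1$ with constant $b_{ij}$ to hard spheres.

We write $\av{\psi_i}=\int\psi_iM_idv$ and $\varpi(v)=(1+|v|^2)^{1/2}$. Primes and stars indicate evaluation at $v'$, $v_*$, $v_*'$. Let $d\mu_{ij}=\mathcal B_{ij}M_iM_{j*}d\omega dvdv_*$, and let $X$ and $Y$ be the Hilbert spaces with the norms
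$$
 \|\psi\|_X^2=\sum_i\av{\varpi^\gamma\psi_i^2},\qquad\|q\|_Y^2=\sum_{i,j}\int q_{ij}^2d\mu_{ij}.
$$
With $F$ we associate
$$
 G_i=\sqrt{F_i/M_i},\quad g_i=\sqrt{c_i},\quad q_{ij}=\frac{G_i'G_{j*}'-G_iG_{j*}}{\eps},\quad
 \mathcal E=\sum_i\int_{\R^3}F_i\log\frac{F_i}{c_iM_i}dv.
$$

A nonnegative $F$, weakly continuous in time with values in $L^1(\Omega\times\R^3)$ and with $F(0)=F^0$, is called a \emph{renormalized solution} to \eqref{1.boltz} if the following holds.
\begin{enumerate}
\item[(S1)] For $\alpha>0$, the function $(G_i^2+\alpha)^{1/2}$ solves, in the sense of distributions, the equation obtained from \eqref{1.boltz} by the chain rule.
\item[(S2)] Each mass is locally conserved: $\pa_tc_i+\diver J_i=0$.
\item[(S3)] For $t>0$, the entropy inequality holds in the form
$$
 \mathcal H(F(t))+\int_0^t\int_\Omega\Big(\|q\|_Y^2+\frac{\sigma}{\eps^2\max_im_i}\mathcal E\Big)dxds\le\mathcal H(F^0).
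$$
\item[(S4)] If $\sigma>0$, the momentum $\mathsf m=\sum_im_i\int vF_idv$ and the stress $\mathsf P=\sum_im_i\int v\otimes vF_idv$ satisfy
$$
 \eps\pa_t\mathsf m+\diver(\mathsf P+\mathsf R)=-\sigma J
$$
weakly, including the initial condition. The defect $\mathsf R$ is a matrix-valued measure on $[0,\infty)\times\Omega$ of total variation at most $C_*\eps^2\mathcal H(F^0)/\sigma$, where $C_*$ depends only on the masses.
\end{enumerate}
Smooth, rapidly decaying solutions have these properties with $\mathsf R=0$, by the $H$-theorem and the inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$. For large data, they are the properties supplied by the DiPerna--Lions construction \cite{DiLi89,DiLi91}; see \cite{Pol00} for mixtures and \cite{LiMa01} for the defect measure. The bath adds only a bounded linear term to that construction. The measure $\mathsf R$ is the part of the approximate stresses that escapes to infinite velocities, and its bound follows from \eqref{a.tail} and (S3) for the approximations. We do not repeat this existence theory, and our proofs use only (S1)--(S4). Section \ref{sec.any} gives a class of models for which existence is elementary.

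The limit is a generalized Maxwell--Stefan system in the sense of \cite{HJT22}. For $g\in\R_+^n$, define $\T_g:X\to Y$ by
$$
 (\T_g\psi)_{ij}=g_j(\psi_i'-\psi_i)+g_i(\psi_{j*}'-\psi_{j*}).
$$
Let $\bm c\in\R^n_+$ with $\sum_ic_i=1$, let $g=\sqrt{\bm c}$, and let $P_L$ be the orthogonal projection onto $L$. The Chapman--Enskog diffusion matrix is the symmetric matrix $\Lambda(\bm c)$ given by
\begin{equation}\label{1.Lam}
 z^T\Lambda(\bm c)z=\sup_{\psi\in X}\Big(2\sum_i(P_Lz)_i\av{v_1\psi_i}-\frac14\|\T_g\psi\|_Y^2\Big),\quad z\in\R^n.
\end{equation}
Given a divergence-free $w\in L^2_{\rm loc}([0,\infty);L^2(\Omega))$, we consider
\begin{equation}\label{1.gms}
 \pa_tc_i+\diver(c_iw+c_iu_i)=0,\quad\sqrt{c_i}u_i=-2\sum_{j=1}^n\Lambda_{ij}(\bm c)\na\sqrt{c_j},\quad\bm c(0)=\bm c^0.
\end{equation}
A \emph{weak solution} is a distributional solution with $c_i\ge0$, $\sum_ic_i=1$, $c_i\in C^0([0,\infty);L^2(\Omega))$, and $\sqrt{c_i}\in L^2_{\rm loc}([0,\infty);H^1(\Omega))$, which satisfies
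\begin{equation}\label{1.ent}
 H(\bm c(t))+4\sum_{i,j}\int_0^t\int_\Omega\Lambda_{ij}(\bm c)\na\sqrt{c_i}\cdot\na\sqrt{c_j}\,dxds=H(\bm c^0),\quad t>0.
\end{equation}

\subsection{Main results and key ideas of the proofs}

The first theorem allows for all masses and all kernels in (A1)--(A2).

\begin{theorem}[Limit with a vanishing heat bath]\label{thm.bath}
Assume (A1)--(A3) and $\sum_ic_i^{\eps,0}=1$. Let $\sigma=\sigma_\eps\to0$ with $\sigma_\eps\ge\eps^\beta$ for some $0<\beta<1/3$, and let $F^\eps$ be renormalized solutions to \eqref{1.boltz}. Then every sequence $\eps\to0$ has a subsequence along which, for all $T>0$,
\begin{equation}\label{1.conv}
 F_i^\eps\to c_iM_i\quad\mbox{strongly in }L^1((0,T)\times\Omega\times\R^3),
\end{equation}
and $J_i^\eps\to c_iu_i$ in the sense of distributions. The limit $\bm c$ is a global weak solution to \eqref{1.gms} with $w=0$. If $\gamma=0$, it solves the Maxwell--Stefan system \eqref{1.ms} with
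\begin{equation}\label{1.D}
 \frac1{D_{ij}}=\frac{m_im_j}{m_i+m_j}\int_{S^2}b_{ij}(\cos\vartheta)(1-\cos\vartheta)d\omega.
\end{equation}
\end{theorem}

The initial velocity distributions need not be close to Maxwellians. Uniform temperature, uniform pressure, and vanishing total flux for $t>0$ are conclusions of the theorem. The weak-strong uniqueness of \cite{HJT22} identifies the limit whenever a strong solution is available.

\begin{corollary}\label{coro}
In the situation of Theorem \ref{thm.bath}, suppose that \eqref{1.gms} with $w=0$ has a solution $\bar{\bm c}\in C^2([0,T]\times\Omega)$ with $\bar c_i>0$. Then the whole family $F_i^\eps$ converges to $\bar c_iM_i$ in $L^1((0,T)\times\Omega\times\R^3)$.
\end{corollary}

No bath is needed if
\begin{equation}\label{1.exch}
 m_i=1,\qquad b_{ij}(s)+b_{ij}(-s)=2b(s)\quad\mbox{for all }i,j,
\end{equation}
with a common function $b$. Replacing $\omega$ by $-\omega$ interchanges $v'$ and $v_*'$. Thus \eqref{1.exch} describes mechanically identical molecules that may exchange their type in a collision, with a probability depending on the two types and on the angle. The same substitution shows that, formally, $F_\Sigma=\sum_iF_i$ solves the one-species Boltzmann equation with kernel $|v-v_*|^\gamma b$. This is exact for the DiPerna--Lions approximations if all pairs are truncated alike. We therefore add the following requirement, where $M=M_i$.
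\begin{enumerate}
\item[(S5)] $F_\Sigma$ is a DiPerna--Lions solution to this one-species equation. In particular,
$$
 \mathcal H_\Sigma(t):=\int_\Omega\int_{\R^3}\Big(F_\Sigma\log\frac{F_\Sigma}M-F_\Sigma+M\Big)dvdx\le\mathcal H_\Sigma(0).
$$
\end{enumerate}

\begin{theorem}[Limit for closed mixtures]\label{thm.closed}
Assume (A1)--(A3), \eqref{1.exch}, and $\sigma=0$. Let $F^\eps$ be renormalized solutions satisfying (S5). Suppose that $F_\Sigma^{\eps,0}$ has the same total mass, momentum, and energy as $M$ and that $\mathcal H_\Sigma(0)\le C\eps^2$. Then every sequence $\eps\to0$ has a subsequence along which \eqref{1.conv} holds and $J^\eps\to w$ in the sense of distributions. The field $w$ is a weak solution to the incompressible Navier--Stokes equations, and $\bm c$ is a global weak solution to \eqref{1.gms}. If $\mathcal H_\Sigma(0)=o(\eps^2)$, then $w=0$. If in addition $\gamma=0$, then $\bm c$ solves \eqref{1.ms} with the coefficients \eqref{1.D}.
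\end{theorem}

Only the sum $F_\Sigma$ is required to be close to equilibrium; the composition is arbitrary. The limit is a Navier--Stokes--Maxwell--Stefan system of the type studied in \cite{ChJu15}. Condition \eqref{1.exch} places no restriction on the numbers $D_{ij}$; see Section \ref{sec.any}.

We now outline the proofs. As in \cite{GoSR04,MaTa07}, we expand the square roots of the distribution functions:
\begin{equation}\label{1.r}
 G_i=g_i+r_i,\qquad\zeta^2=\sum_i\av{\varpi^2r_i^2}.
\end{equation}
In Theorem \ref{thm.bath}, the entropy inequality bounds $\zeta$ in $L^2$ by $\eps/\sqrt\sigma$, up to a logarithm. This does not bound the fluxes, which are of the size $\zeta/\eps$. Collisions, however, control $r/\eps$ modulo the kernel of $\T_g$, and we show that they do so uniformly up to the boundary of the simplex. This suffices to pass to the limit in the relative fluxes
$$
 V_i=J_i-\theta_iJ,\qquad\theta_i=c_i/p\quad(\theta_i=0\mbox{ if }p=0).
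$$

It remains to show that the total flux $J$, which may be large and oscillating, does not transport the composition. First, the momentum balance makes $p$ an approximate solution to a heat equation, so that local averages of $p$ are close to one. This still allows for small, dense clumps of gas. We exclude them by writing the space-time gradient of $p$ as the divergence of a small measure plus a lower-order term, and by using the weak $L^1$ bound for singular integrals, as in Allard's strong constancy lemma \cite{All86}. Consequently, $J$ is small on scales larger than $\sqrt\eps$. On smaller scales, $\theta_i$ is almost constant, because particles travel along straight lines. Hence $\theta_iJ$ tends weakly to zero.

Our results do not decide whether weak solutions are unique, which is why subsequences appear. They also do not cover closed mixtures with general kernels, and we do not claim that the exponent $1/3$ is optimal.

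Section \ref{sec.Lam} deals with the operator $\T_g$ and the matrix $\Lambda(\bm c)$. Section \ref{sec.lim} contains a convergence criterion, which is verified in Section \ref{sec.bath} for Theorem \ref{thm.bath} and in Section \ref{sec.closed} for Theorem \ref{thm.closed}. Examples follow in Section \ref{sec.ex}, and Appendix \ref{app} collects elementary entropy bounds.

\subsection*{Notation}
We set $\R_+=[0,\infty)$ and $\Omega_T=(0,T)\times\Omega$. The symbol $\|\cdot\|_s$ denotes the norm of $L^s(\Omega_T)$, and $\|\cdot\|_1$ also denotes the total variation of a measure. The parameter $\eps$ is small, and the index $\eps$ is often omitted. Constants $C$ may depend on $T$, the masses, the kernels, $\beta$, and the bounds in the assumptions, but not on $\eps$. Since $T$ is arbitrary, we freely use estimates on a longer time interval.

\section{Properties of the matrix $\Lambda(\bm c)$}\label{sec.Lam}

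The measures $\mu_{ij}$ are invariant under the exchange of pre- and post-collisional velocities and under the exchange of the two particles. Therefore, for $h,\psi\in X$,
\begin{equation}\label{2.sym}
 \frac14(\T_gh,\T_g\psi)_Y=-\sum_i\av{\psi_i(\mathcal L_gh)_i},\quad
 (\mathcal L_gh)_i=\sum_jg_j\int\mathcal B_{ij}M_{j*}(\T_gh)_{ij}d\omega dv_*.
\end{equation}
The linearized collision operator splits as $\mathcal L_g=K_g-\nu_g$, where $\nu_g$ multiplies the $i$th component by $\sum_jg_j^2\int\mathcal B_{ij}M_{j*}d\omega dv_*$. This function is comparable to $|g|^2\varpi^\gamma$. We use the following known result \cite{Ber23,BGPS13}: \emph{if all $g_i$ are positive and $\mathcal B_{ij}\le C(1+|v-v_*|)$, then $K_g$ is compact on $\bigoplus_iL^2(M_idv)$.} Now $K_g$ is a quadratic polynomial in $g$, and its coefficients are linear combinations of finitely many of its values at positive vectors. Hence $K_g$ is compact and norm continuous for all $g\in\R_+^n$.

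For $g\ne0$, let
$$
 N_g=\big\{\big(\alpha_i+g_im_i(a\cdot v+a_0|v|^2)\big)_{i=1}^n:\ \alpha\in\R^n,\ a\in\R^3,\ a_0\in\R\big\}.
$$
This space has dimension $n+4$, even if some $g_i$ vanish. So the orthogonal projection $\Pi_g$ of $X$ onto $N_g$ depends smoothly on $g$. We note that
\begin{equation}\label{2.fluxN}
 \av{v\psi_i}=g_ia\quad\mbox{for }\psi\in N_g.
\end{equation}

\begin{lemma}\label{lem.gap}
There is $C>0$ such that, for all $g\in\R_+^n$ with $1/2\le|g|^2\le2$ and all $\psi\in X$,
$$
 C^{-1}\|\psi-\Pi_g\psi\|_X\le\|\T_g\psi\|_Y\le C\|\psi-\Pi_g\psi\|_X.
$$
\end{lemma}

\begin{proof}
Conservation of momentum and energy gives $N_g\subset\ker\T_g$. The upper bound then follows from $\mathcal B_{ij}\le C\varpi^\gamma\varpi_*^\gamma$.

We claim that $\ker\T_g=N_g$. Let $\T_g\psi=0$ and choose $k$ with $g_k>0$. The component $(k,k)$ shows that $\psi_k$ is a one-species collision invariant. After subtracting an element of $N_g$, we may thus assume that $\psi_k=0$. The component $(i,k)$ now gives $\psi_i(v')=\psi_i(v)$ almost everywhere. We have $v'-v=\frac{m_k}{m_i+m_k}(\xi+|\xi|\omega)$ with $\xi=v_*-v$. For fixed $\omega$, the map $\xi\mapsto\xi+|\xi|\omega$ is a diffeomorphism from the complement of a half-line onto the half-space $\{z:z\cdot\omega>0\}$. Hence $\psi_i$ is constant, which proves the claim.

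If the lower bound fails, there are $g^k\to g$ and $\psi^k$ with $\|\psi^k\|_X=1$, $\Pi_{g^k}\psi^k=0$, and $\T_{g^k}\psi^k\to0$. Every weak limit of $\psi^k$ belongs to $N_g$ and is orthogonal to $N_g$. So $\psi^k\rightharpoonup0$ and $K_{g^k}\psi^k\to0$. Then \eqref{2.sym} implies that $\liminf\|\T_{g^k}\psi^k\|_Y>0$, a contradiction.
\end{proof}

For general $\gamma$, we define
\begin{equation}\label{2.D}
 \frac1{D_{ij}}=\frac12\int m_i^2(v_1'-v_1)^2d\mu_{ij}.
\end{equation}

\begin{lemma}\label{lem.Lam}
Let $\bm c\in\R_+^n$, $\sum_ic_i=1$, and $g=\sqrt{\bm c}$.
\begin{enumerate}
\item[(i)] The matrix $\Lambda(\bm c)$ is well defined and depends smoothly on $g$. With the coefficients \eqref{2.D}, it satisfies $C^{-1}P_L\le A^{BD}(\bm c)\le\Lambda(\bm c)\le CP_L$.
\item[(ii)] Let $z_1,\ldots,z_n\in\R^3$ with $\sum_ig_iz_i=0$. If $h\in X$ solves $(\mathcal L_gh)_i=v\cdot z_i$ for all $i$, then $\sum_j(P_L)_{ij}\av{vh_j}=-\sum_j\Lambda_{ij}(\bm c)z_j$.
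\item[(iii)] If $\gamma=0$, then \eqref{2.D} agrees with \eqref{1.D} and $\Lambda(\bm c)=A^{BD}(\bm c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (i).} By \eqref{2.fluxN}, the functional $\ell_z(\psi)=\sum_i(P_Lz)_i\av{v_1\psi_i}$ vanishes on $N_g$. By Lemma \ref{lem.gap}, the bilinear form $\frac14(\T_g\cdot,\T_g\cdot)_Y+(\Pi_g\cdot,\Pi_g\cdot)_X$ is uniformly coercive, and it is smooth in $g$. The Lax--Milgram lemma gives a unique $\chi_z\in N_g^\perp$, smooth in $g$ and linear in $z$, such that
$$
 \tfrac14(\T_g\chi_z,\T_g\psi)_Y=\ell_z(\psi)\quad\mbox{for all }\psi\in X.
$$
It maximizes \eqref{1.Lam}, and $\Lambda(\bm c)z=P_L(\av{v_1\chi_{z,i}})_i$. This proves the smoothness and the upper bound. For $\psi_i=m_iy_iv_1$ with $y\in\R^n$, conservation of momentum gives
\begin{equation}\label{2.lin}
 (\T_g\psi)_{ij}=(g_jy_i-g_iy_j)m_i(v_1'-v_1).
\end{equation}
Thus $\frac14\|\T_g\psi\|_Y^2=y^TA(\bm c)y$ and $\ell_z(\psi)=y\cdot P_Lz$. Maximizing over $y$ yields $\Lambda\ge A^{BD}$. Finally, $A^{BD}\ge C^{-1}P_L$ because $A(\bm c)$ is bounded.

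\emph{Proof of (ii).} Define $\chi_z^k$ like $\chi_z$, with $v_k$ in place of $v_1$. By \eqref{2.sym}, we have $h=-\sum_{k=1}^3\chi^k_{z^k}$ modulo $N_g$, where $z^k\in L$ collects the $k$th components of $z_1,\ldots,z_n$. The problem is invariant under orthogonal transformations of $v$. So $\chi_z^k$ is even in $v_l$ for $l\ne k$, and $P_L(\av{v_k\chi^k_{z,i}})_i=\Lambda z$. Together with \eqref{2.fluxN}, this gives the statement.

\emph{Proof of (iii).} Let $\bar m=m_im_j/(m_i+m_j)$. Then $m_i(v'-v)=\bar m(|v-v_*|\omega-(v-v_*))$, and the mean of $|v-v_*|^2$ under $M_iM_{j*}$ is $3/\bar m$. This turns \eqref{2.D} into \eqref{1.D} and shows that
$$
 \int\mathcal B_{ij}M_{j*}m_i(v'-v)d\omega dv_*=-\frac v{D_{ij}}.
$$
By \eqref{2.lin}, the function $\psi_i=m_iy_iv_1$ satisfies $(\mathcal L_g\psi)_i=-(A(\bm c)y)_iv_1$. Choosing $y=A^{BD}(\bm c)z$, we obtain $\chi_z=\psi$ modulo $N_g$, and hence $\Lambda z=A^{BD}z$.
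\end{proof}

\section{A convergence criterion}\label{sec.lim}

Both theorems will follow from the next result. Recall the definition \eqref{1.r} of $\zeta$.

\begin{proposition}\label{prop}
Assume (A1)--(A3), and let $F^\eps$ satisfy (S1)--(S3) with $0\le\sigma_\eps\to0$. Suppose that, for every $T>0$,
\begin{equation}\label{3.H1}
 \|\zeta\|_2+\|p-1\|_1\le C\eps^{5/6}.
\end{equation}
Suppose also that there are vector fields $w^\eps$, bounded in $L^2(\Omega_T)$ for every $T$, such that
\begin{equation}\label{3.H2}
 \sup_{0<t<T}\Big|\int_0^t\int_\Omega\theta_i(J-w^\eps)\cdot\Phi\,dxds\Big|\to0
\end{equation}
for all $i$ and all $\Phi\in C^1([0,T]\times\Omega;\R^3)$. Then, along a subsequence, \eqref{1.conv} holds, $w^\eps\rightharpoonup w$ with $\diver w=0$, and $J_i^\eps\to c_iw+c_iu_i$ in the sense of distributions, where $\bm c$ is a weak solution to \eqref{1.gms}.
\end{proposition}

The assumptions of the proposition are in force throughout this section. By (S3) and Lemma \ref{lem.app},
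\begin{equation}\label{3.basic}
 \sup_t\sum_i\int_\Omega\av{\varpi^2G_i^2}dx+\int_{\Omega_T}\Big(\|q\|_Y^2+\frac\sigma{\eps^2}\sum_i\av{r_i^2}\Big)dxdt\le C.
\end{equation}
Inserting $G_i=g_i+r_i$ into the moments gives
\begin{equation}\label{3.mom}
 \eps J_i=2g_i\av{vr_i}+\av{vr_i^2},\qquad\eps|J_i|+|\mathsf P-pI|\le C(\sqrt p\,\zeta+\zeta^2).
\end{equation}
Neither \eqref{3.basic} nor \eqref{3.mom} uses \eqref{3.H1} or \eqref{3.H2}.

\subsection{Translation estimate}

Let $\widetilde G_i=(G_i^2+\eps)^{1/2}$. Since $(G_i'G_{j*}')^2-(G_iG_{j*})^2=\eps q_{ij}(2G_iG_{j*}+\eps q_{ij})$, property (S1) becomes
\begin{equation}\label{3.tr}
 (\eps\pa_t+v\cdot\na)\widetilde G_i=S_i+\widetilde S_i,\qquad
 S_i=\frac{G_i}{\widetilde G_i}\sum_j\int\mathcal B_{ij}M_{j*}q_{ij}G_{j*}d\omega dv_*.
\end{equation}
Using $\widetilde G_i\ge\sqrt\eps$ and $|g_i^2-G_i^2|\le2G_i|r_i|+r_i^2$, we estimate the remainder by
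$$
 |\widetilde S_i|\le\sqrt\eps\sum_j\int\mathcal B_{ij}M_{j*}q_{ij}^2d\omega dv_*+\frac{C\sigma}\eps\Big(|r_i|+\frac{r_i^2}{\sqrt\eps}\Big).
$$
The Cauchy--Schwarz inequality and \eqref{3.basic} show that
\begin{equation}\label{3.S}
 \|\av{|S_i|}\|_1\le C,\qquad\|\av{|\widetilde S_i|}\|_1\le C(\sqrt\eps+\sqrt\sigma).
\end{equation}

\begin{lemma}\label{lem.tr}
If $0<s\le1$, $0\le\tau\le\eps s$, and $|y|\le s$, then
$$
 \|\theta_i(\cdot+\tau,\cdot+y)-\theta_i\|_1\le C(s+\sqrt\eps),
$$
and the same estimate holds for $c_i$.
\end{lemma}

\begin{proof}
We integrate \eqref{3.tr} along characteristics and use \eqref{3.S}. For $0<s'\le2$,
$$
 \int_{\R^3}M_i(v)\big\|\widetilde G_i(\cdot+\eps s',\cdot+s'v,v)-\widetilde G_i(\cdot,\cdot,v)\big\|_1dv\le Cs'.
$$
Since $|\widetilde G_i-g_i|\le\sqrt\eps+|r_i|$, assumption \eqref{3.H1} leads to
\begin{equation}\label{3.avg}
 \int_{|v|\le2}\|g_i(\cdot+\eps s',\cdot+s'v)-g_i\|_1dv\le C(s'+\sqrt\eps).
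\end{equation}
Now compare both $g_i(t,x)$ and $g_i(t+\tau,x+y)$ with $g_i(t+2\eps s,x+z)$, and average over $|z|\le s$. The first difference is controlled by \eqref{3.avg} with $s'=2s$, the second one by \eqref{3.avg} with $s'=2s-\tau/\eps\in[s,2s]$. This proves the estimate for $g_i$, and hence for $\min\{g_i,1\}^2$. The latter function differs from $c_i$ and from $\theta_i$ by at most $2|p-1|$, so \eqref{3.H1} completes the proof.
\end{proof}

\subsection{The relative fluxes}

We introduce
$$
 E=\{(t,x)\in\Omega_T:\ 1/2\le p\le2,\ \zeta^2\le\eps\},\qquad h^\eps=1_E\frac{r-\Pi_gr}\eps.
$$
On $E$, we write $P_L=I-g\otimes g/p$.

\begin{lemma}\label{lem.rel}
It holds that $|\Omega_T\setminus E|\to0$, the family $h^\eps$ is bounded in $L^2(\Omega_T;X)$, and
\begin{align}
 \T_gh^\eps-1_Eq&\to0\quad\mbox{in }L^2(\Omega_T;Y),\label{3.q}\\
 V_i-2g_i\sum_j(P_L)_{ij}\av{vh_j^\eps}&\to0\quad\mbox{in }L^1(\Omega_T).\label{3.V}
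\end{align}
\end{lemma}

\begin{proof}
By \eqref{3.H1}, we have $\|\zeta^2/\eps\|_1\le C\eps^{2/3}$ and $\int_{\Omega_T\setminus E}(1+p)dxdt\le C\eps^{2/3}$. The definition of $q$ gives
$$
 \eps q_{ij}=(\T_gr)_{ij}+r_i'r_{j*}'-r_ir_{j*}.
$$
The invariance of $\mu_{ij}$ and $\mathcal B_{ij}\le C\varpi\varpi_*$ bound the $Y$ norm of the quadratic terms by $C\zeta^2$. Hence, on $E$,
$$
 \|\T_gh^\eps-q\|_Y^2\le C\zeta^4/\eps^2\le C\zeta^2/\eps.
$$
This proves \eqref{3.q}. The bound for $h^\eps$ follows from Lemma \ref{lem.gap} and \eqref{3.basic}.

On $E$, we deduce from \eqref{3.mom} that $V_i=2\eps^{-1}g_i\sum_j(P_L)_{ij}\av{vr_j}+O(\zeta^2/\eps)$. By \eqref{2.fluxN}, the part $\Pi_gr$ does not contribute to this sum. Outside $E$, we have $h^\eps=0$ and
$$
 \int_{\Omega_T\setminus E}|V_i|dxdt\le\frac C\eps\big(\eps^{1/3}\|\zeta\|_2+\|\zeta\|_2^2\big)\le C\eps^{1/6}.
$$
This shows \eqref{3.V}.
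\end{proof}

\subsection{Proof of Proposition \ref{prop}}

We restore the index $\eps$ and extract subsequences without relabeling, using a diagonal argument in $T$.

\emph{Step 1: Strong convergence.} We have $J_i^\eps=V_i^\eps+\theta_i^\eps w^\eps+\theta_i^\eps(J^\eps-w^\eps)$. By Lemma \ref{lem.rel}, the sum of the first two terms is bounded in $L^2$, up to a remainder that vanishes in $L^1$. Hence (S2) and \eqref{3.H2} give, for $\phi\in C^\infty(\Omega)$ and uniformly in $0\le s\le t\le T$,
$$
 \Big|\int_\Omega(c_i^\eps(t)-c_i^\eps(s))\phi dx\Big|\le C_\phi\sqrt{t-s}+o(1).
$$
Thus $\int_\Omega c_i^\eps(t)\phi dx$ converges uniformly in $t$, for all $\phi$, along a subsequence. It follows that the spatial mollifications of $c_i^\eps$ converge in $L^1(\Omega_T)$. Lemma \ref{lem.tr} then yields $c_i^\eps\to c_i$ in $L^1(\Omega_T)$, and $\sum_ic_i=1$ by \eqref{3.H1}. With $g_i=\sqrt{c_i}$, we obtain
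\begin{equation}\label{3.G}
 \int_{\Omega_T}\av{\varpi^2(G_i^\eps-g_i)^2}dxdt\to0,
\end{equation}
which implies \eqref{1.conv}.

We may assume that $w^\eps\rightharpoonup w$, $h^\eps\rightharpoonup h$, and $q^\eps\rightharpoonup q$ weakly in the respective $L^2$ spaces. The functions $1_Eg_i^\eps$, $1_EP_L$, and $\theta_i^\eps$ are bounded and converge in measure. So Lemma \ref{lem.rel} shows that $q=\T_gh$ and that
\begin{equation}\label{3.limV}
 \pa_tc_i+\diver(c_iw+V_i)=0,\quad c_i(0)=c_i^0,\qquad V_i=2g_i\sum_j(P_L)_{ij}\av{vh_j},
\end{equation}
where $c_iw+V_i$ is the distributional limit of $J_i^\eps$. Summation over $i$ gives $\diver w=0$.

\emph{Step 2: The force-flux relations.} Let $\widetilde q_{ij}$ be the weak $L^2$ limit of $(G_i^\eps/\widetilde G_i^\eps)q_{ij}^\eps$. On the set $\{g_i>0\}$, the quotient converges to one in measure, so $\widetilde q_{ij}=q_{ij}$ there. By \eqref{3.S} and \eqref{3.G}, we can pass to the limit in \eqref{3.tr}:
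$$
 v\cdot\na g_i=\sum_jg_j\int\mathcal B_{ij}M_{j*}\widetilde q_{ij}d\omega dv_*.
$$
The right-hand side belongs to $L^2(\Omega_T;L^2(\varpi^{-\gamma}M_idv))$. Hence $\na g_i\in L^2(\Omega_T)$, and for almost every $(t,x)$,
\begin{equation}\label{3.cell}
 (\mathcal L_gh)_i=v\cdot\na g_i\quad\mbox{whenever }g_i>0.
\end{equation}

At points where $g_i=0$, we replace $h_i$ by zero. This changes neither the fluxes in \eqref{3.limV} nor the equations \eqref{3.cell} for the species that are present. Afterwards, $(\mathcal L_gh)_i=0$ for the absent species. Since $\na g_i=0$ almost everywhere on $\{g_i=0\}$, the equation in \eqref{3.cell} now holds for all $i$. Moreover, $\sum_ig_i\na g_i=0$. Lemma \ref{lem.Lam}(ii) gives
$$
 V_i=-2g_i\sum_j\Lambda_{ij}(\bm c)\na g_j,
$$
which is the flux $c_iu_i$ in \eqref{1.gms}.

\emph{Step 3: The entropy identity.} We have $c_i\in L^2(0,T;H^1(\Omega))$ and $\pa_tc_i\in L^2(0,T;H^{-1}(\Omega))$. Thus $c_i\in C^0([0,T];L^2(\Omega))$, and $\log(c_i+\alpha)$ is an admissible test function for $\alpha>0$. The term containing $w$ vanishes, since $\diver w=0$. The remaining integrand
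$$
 \frac{V_i\cdot\na c_i}{c_i+\alpha}=-\frac{4c_i}{c_i+\alpha}\sum_j\Lambda_{ij}(\bm c)\na g_i\cdot\na g_j
$$
is dominated by $C\sum_j|\na g_j|^2$. Letting $\alpha\to0$ proves \eqref{1.ent}. For system \eqref{1.ms}, this absence of anomalous dissipation is known from \cite{BGT25}. \qed

\section{Mixtures in contact with a vanishing heat bath}\label{sec.bath}

We assume the hypotheses of Theorem \ref{thm.bath} and set $\delta=\eps|\log\eps|^{1/2}/\sqrt\sigma$. Since $\beta<1/3$,
\begin{equation}\label{4.delta}
 \eps\le\delta\le\delta|\log\eps|\le C\eps^{5/6}.
\end{equation}
By (S2), we have $\int_\Omega p(t)dx=1$ for all $t$. Estimate \eqref{a.w} and (S3) give $\|\zeta\|_2\le C\delta$. With $\mathsf S=\mathsf P-pI+\mathsf R$, properties (S2) and (S4) read
\begin{equation}\label{4.sys}
 \pa_tp+\diver J=0,\qquad\eps\pa_t\mathsf m+\na p+\diver\mathsf S=-\sigma J,
\end{equation}
and \eqref{3.mom} implies that
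\begin{equation}\label{4.small}
 \eps\|J\|_1+\|\mathsf m\|_1+\|\mathsf S\|_1\le C\delta.
\end{equation}

Convolutions in space and time are taken in the variables $y=(t/\eps,x)\in\R^4$, while norms always refer to $dxdt$. Let $\Gamma$ be the fundamental solution to the Laplacian in $\R^4$, and let $\chi\in C_c^\infty(B_1)$ be radial, nonincreasing, and equal to one near the origin. The field $\mathcal K=\chi\na_y\Gamma$ satisfies $\diver_y\mathcal K=\delta_0-\rho$, where $\delta_0$ is the Dirac mass and $\rho$ is a smooth radial probability density supported in $B_1$. For $\lambda>0$, we set $\mathcal K_\lambda(y)=\lambda^{-3}\mathcal K(y/\lambda)$ and $\rho_\lambda(y)=\lambda^{-4}\rho(y/\lambda)$.

\subsection{Estimate of the pressure}

\begin{lemma}\label{lem.p}
It holds that $\|p-1\|_1\le C\delta|\log\eps|$.
\end{lemma}

\begin{proof}
We choose $\lambda=\eps/\sigma$, so that $\eps\le\lambda\le\eps^{2/3}$.

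\emph{Step 1: Local averages.} By \eqref{4.sys} and $p(0)=1$, the distribution $U=p-1-\lambda\diver\mathsf m$ solves
$$
 \sigma\pa_tU-\Delta U=\lambda\Delta\diver\mathsf m+\diver\diver\mathsf S,\qquad U(0)=-\lambda\diver\mathsf m(0).
$$
Let $\varphi$ belong to a bounded set of smooth functions supported in the unit ball of $\R^3$, and let $\varphi_\lambda=\lambda^{-3}\varphi(\cdot/\lambda)$. The heat semigroup on the torus satisfies
$$
 \|\na^ke^{\tau\Delta}\varphi_\lambda\|_{L^1(\Omega)}\le C(\tau+\lambda^2)^{-k/2}e^{-\tau},\quad k=1,2,3.
$$
The integrals of these bounds over $\tau>0$ are at most $C$, $C|\log\lambda|$, and $C/\lambda$, respectively. Duhamel's formula with $\tau=t/\sigma$ therefore gives, for the convolution in $x$,
$$
 \|\varphi_\lambda*U\|_1\le C\big(\sigma\lambda\|\mathsf m(0)\|_{L^1(\Omega)}+\|\mathsf m\|_1+|\log\lambda|\,\|\mathsf S\|_1\big)\le C\delta|\log\eps|.
$$
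We have used \eqref{3.basic}, \eqref{4.small}, and $\sigma\lambda=\eps$. Furthermore, $\|\varphi_\lambda*\lambda\diver\mathsf m\|_1\le C\delta$. We apply these estimates to $\varphi=\rho(y_0,\cdot)$ and integrate over $y_0$:
\begin{equation}\label{4.avg}
 \int_\eps^T\int_\Omega|\rho_\lambda*p-1|dxdt\le C\delta|\log\eps|.
\end{equation}

\emph{Step 2: Small scales.} Equations \eqref{4.sys} express the full gradient of $p$:
$$
 \eps\pa_tp=-\diver(\eps J),\qquad\na p=-\eps\pa_t\mathsf m-\diver\mathsf S-\sigma J.
$$
This has the form $\na_yp=\diver_y\mathsf T+f$ with $f=(0,-\sigma J)$. By \eqref{4.small}, we have $\|\mathsf T\|_1\le C\delta$ and $\|f\|_1\le C\delta/\lambda$. For $\eps<t<T$, it follows that
$$
 p=\rho_\lambda*p+\mathcal K_\lambda*f+Z,\qquad Z=\mathcal K_\lambda*\diver_y\mathsf T.
$$
The $L^1$ norm of $\mathcal K_\lambda*f$ is at most $C\lambda\|f\|_1\le C\delta$. The operator $\mathsf T\mapsto Z$ is a Calder\'on--Zygmund operator. It is of weak type $(1,1)$ \cite[Chapter II]{Ste70}, with a constant that is independent of $\lambda$ by scaling. Therefore,
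\begin{equation}\label{4.weak}
 \big|\{(t,x)\in(\eps,T)\times\Omega:|Z|>s\}\big|\le\frac{C\delta}s\quad\mbox{for }s>0.
\end{equation}
To apply the theorem on $\R^4$, we extend $\mathsf T$ periodically in $x$ and restrict it to $(0,T+1)\times(-1,2)^3$, which contains all points seen by the kernel. Since $\mathsf T$ is only a measure, we first mollify the equation on a scale tending to zero. The mollifications of $Z=p-\rho_\lambda*p-\mathcal K_\lambda*f$ converge in $L^1$, so \eqref{4.weak} persists in the limit.

\emph{Step 3: Conservation of mass.} Because $p\ge0$,
$$
 (1-p)_+\le|\rho_\lambda*p-1|+|\mathcal K_\lambda*f|+\min\{1,|Z|\}.
$$
By \eqref{4.weak}, the integral of the last term is at most $\int_0^1\min\{T,C\delta/s\}ds\le C\delta|\log\eps|$. The times $t<\eps$ contribute at most $\eps$ to the integral of $(1-p)_+$. With \eqref{4.avg}, we conclude that $\|(1-p)_+\|_1\le C\delta|\log\eps|$. Finally, $\int_\Omega p\,dx=1$ implies that $\|p-1\|_1=2\|(1-p)_+\|_1$.
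\end{proof}

In view of \eqref{4.delta}, we have proved \eqref{3.H1}. The proof of Lemma \ref{lem.tr} did not use \eqref{3.H2}, so that lemma is now available.

\subsection{Estimate of the total flux}

\begin{lemma}\label{lem.J}
Condition \eqref{3.H2} holds with $w^\eps=0$.
\end{lemma}

\begin{proof}
Fix $\Phi$ and $t\le T$; the constants below do not depend on $t$. By \eqref{3.mom},
$$
 \int_0^\eps\int_\Omega|J|dxds\le\frac C\eps\big(\sqrt\eps\|\zeta\|_2+\|\zeta\|_2^2\big)\le C\eps^{1/3}.
$$
It remains to test $J$ with $\Psi=1_{\{\eps<s<t\}}\theta_i\Phi$, extended by zero. Let $\Psi^\sharp=\rho_{\sqrt\eps}*\Psi$. This function is smooth and vanishes near $s=0$. In the rest of the proof, integrals and norms are taken over $\Omega_{T+1}$. Lemma \ref{lem.tr} gives
$$
 |\Psi|+|\Psi^\sharp|\le C,\qquad\|\Psi-\Psi^\sharp\|_1\le C\sqrt\eps,\qquad|\na_y\Psi^\sharp|\le C/\sqrt\eps.
$$
In particular, $\|(\Psi-\Psi^\sharp)\sqrt p\|_2^2\le C(\|\Psi-\Psi^\sharp\|_1+\|p-1\|_1)\le C\sqrt\eps$. Hence \eqref{3.mom} yields
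$$
 \Big|\int(\Psi-\Psi^\sharp)\cdot J\Big|\le\frac C\eps\big(\eps^{1/4}\|\zeta\|_2+\|\zeta\|_2^2\big)\le C\eps^{1/12}.
$$
For the smooth part, we use the momentum balance in \eqref{4.sys}:
$$
 \Big|\int\Psi^\sharp\cdot J\Big|=\frac1\sigma\Big|\int\big(\mathsf m\cdot\eps\pa_s\Psi^\sharp+(p-1)\diver\Psi^\sharp+\mathsf S:\na\Psi^\sharp\big)\Big|\le\frac{C\eps^{5/6}}{\sigma\sqrt\eps}\le C\eps^{1/3-\beta}.
$$
All three bounds tend to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm.bath} and Corollary \ref{coro}}

By Lemmas \ref{lem.p} and \ref{lem.J}, Proposition \ref{prop} applies with $w=0$. If $\gamma=0$, Lemma \ref{lem.Lam}(iii) turns \eqref{1.gms} into \eqref{1.ms}. This proves the theorem.

For the corollary, we use \cite[Theorem 3]{HJT22} with the logarithmic entropy. It concerns \eqref{1.gms} with $w=0$ and $\Lambda=B^{BD}$, where $B(\bm c)$ is symmetric with range $L$, is bounded and Lipschitz continuous when all $c_i$ stay away from zero, and has nonzero eigenvalues bounded from below by a positive constant. It states that a weak solution satisfying the entropy inequality coincides with a strong solution that has the same initial datum, is bounded away from zero, has bounded second spatial derivatives, and satisfies the entropy identity. The result is formulated with no-flux boundary conditions. Its proof is a Gronwall argument on $[0,T]$, which applies unchanged on the torus.

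By Lemma \ref{lem.Lam}(i), the Bott--Duffin inverse $B$ of $\Lambda$ has the required properties. Thus every limit point of $F_i^\eps$ equals $\bar c_iM_i$ on $(0,T)$. \qed

\section{Closed mixtures}\label{sec.closed}

We prove Theorem \ref{thm.closed}. Let $G_\Sigma=\sqrt{F_\Sigma/M}=(\sum_jG_j^2)^{1/2}$ and $\zeta_\Sigma^2=\av{\varpi^2(G_\Sigma-1)^2}$.

\emph{Step 1: The total distribution.} By (S5) and Lemma \ref{lem.app},
\begin{equation}\label{5.tot}
 \sup_t\int_\Omega\av{(G_\Sigma-1)^2}dx\le\mathcal H_\Sigma(0)\le C\eps^2,\qquad\|\zeta_\Sigma\|_2^2\le C\eps^2|\log\eps|.
\end{equation}
Since $|p-1|\le2\zeta_\Sigma+\zeta_\Sigma^2$, the bound for $p$ in \eqref{3.H1} holds. The field $w^\eps=2\av{v(G_\Sigma-1)}/\eps$ satisfies
$$
 \|w^\eps\|_2^2\le C\mathcal H_\Sigma(0)/\eps^2,\qquad|J-w^\eps|\le\zeta_\Sigma^2/\eps.
$$
Thus $J-w^\eps\to0$ in $L^1(\Omega_T)$, which gives \eqref{3.H2}.

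\emph{Step 2: The individual species.} As the masses are equal, $v'$ and $v_*'$ do not depend on $(i,j)$, and all measures $\mu_{ij}$ are comparable to $\mu=\mu_{11}$. The triangle inequality in $\R^n$, applied in the index $j$, gives
$$
 |G_i'G_{\Sigma*}'-G_iG_{\Sigma*}|\le\eps\Big(\sum_jq_{ij}^2\Big)^{1/2}.
$$
Since $G_i\le G_\Sigma$, it follows that, for almost every $(t,x)$,
$$
 \|G_i'-G_i\|_{L^2(\mu)}\le C\eps\|q\|_Y+2\|G_i(G_{\Sigma*}-1)\|_{L^2(\mu)}\le C\big(\eps\|q\|_Y+(1+\zeta_\Sigma)\zeta_\Sigma\big).
$$
We apply Lemma \ref{lem.gap} with $g$ equal to the $k$th unit vector, $k\ne i$, and with the function $\psi$ whose only nonzero component is $\psi_i=G_i$. This bounds the $L^2(Mdv)$ distance of $G_i$ from the constants by $C\|G_i'-G_i\|_{L^2(\mu)}$. The norm of $r_i$ is at most twice this distance, because $g_i=\av{G_i^2}^{1/2}$. Therefore,
\begin{equation}\label{5.r}
 \av{r_i^2}\le C(\eps^2\|q\|_Y^2+\zeta_\Sigma^2)\quad\mbox{on }\{\zeta_\Sigma\le1\}.
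\end{equation}

To insert the weight, we note that $|r_i|\le|G_\Sigma-1|+2+\zeta_\Sigma$. On $\{\zeta_\Sigma>1\}$, this gives $\zeta\le C\zeta_\Sigma$. On $\{\zeta_\Sigma\le1\}$, we use it for $|v|^2>16|\log\eps|$, and we use \eqref{5.r} for the remaining velocities. In both cases,
$$
 \zeta^2\le C|\log\eps|\big(\eps^2\|q\|_Y^2+\zeta_\Sigma^2\big)+C\eps^2.
$$
By \eqref{3.basic} and \eqref{5.tot}, we obtain $\|\zeta\|_2\le C\eps|\log\eps|$. This completes the verification of \eqref{3.H1}.

\emph{Step 3: End of the proof.} Proposition \ref{prop} gives \eqref{1.conv} and \eqref{1.gms}, where $w$ is the limit of $J^\eps$. If $\mathcal H_\Sigma(0)=o(\eps^2)$, then $w=0$ by Step 1. The statement for $\gamma=0$ follows from Lemma \ref{lem.Lam}(iii).

The equation for $w$ is provided by the theorem of Levermore and Masmoudi \cite{LeMa10}, which covers cutoff kernels such as $|v-v_*|^\gamma b$. It applies to DiPerna--Lions solutions of the one-species equation on a torus, in the present scaling and normalization, with initial relative entropy $O(\eps^2)$. It states that the fluctuations $(F_\Sigma/M-1)/\eps$ are weakly compact and that the velocity of every limit point is a global weak solution to the incompressible Navier--Stokes equations. This velocity is the limit of $J^\eps$. \qed

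\section{Examples}\label{sec.ex}

\subsection{Hard spheres}

Let $\gamma=1$ and $b_{ij}=d_{ij}^2/4$, where $d_{ij}$ is the sum of the two radii. Formula \eqref{2.D} gives
$$
 D_{ij}=\frac3{8d_{ij}^2}\Big(\frac{m_i+m_j}{2\pi m_im_j}\Big)^{1/2},
$$
the classical first Chapman--Enskog approximation \cite{ChCo70}. Theorem \ref{thm.bath} applies for all radii and masses. The exact limit is \eqref{1.gms}, and Lemma \ref{lem.Lam}(i) recovers the known variational fact that the constant-coefficient matrix $A^{BD}(\bm c)$ is a lower bound for $\Lambda(\bm c)$.

\subsection{Arbitrary diffusion coefficients}\label{sec.any}

Let any numbers $D_{ij}=D_{ji}>0$, $i\ne j$, be given. We show that \eqref{1.ms} is the global limit of a closed Boltzmann system with unique bounded solutions.

Take $\gamma=0$, $m_i=1$, and a positive even function $b$, bounded from above and below. Set $\nu=\int b\,d\omega$ and $\nu_1=\int b|\cos\vartheta|d\omega$. The kernels
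$$
 b_{ij}(s)=b(s)(1+\kappa_{ij}\operatorname{sign}s),\quad0\le\kappa_{ij}=\kappa_{ji}<1,
$$
satisfy (A2) and \eqref{1.exch}, and \eqref{1.D} becomes $1/D_{ij}=(\nu-\kappa_{ij}\nu_1)/2$. We choose $\nu=2\max_{i\ne j}1/D_{ij}$ and concentrate $b$ near $s=\pm1$, so that $\nu-\nu_1<2\min_{i\ne j}1/D_{ij}$. Then all prescribed values are attained by suitable $\kappa_{ij}$.

Let $\bm c^0$ be any measurable function with values in the simplex, and let $F_i^0=c_i^0M$. If $f=(F_i/M)_i$ takes values in the simplex, the loss term in its equation is $\nu f_i$. The gain terms $\mathcal G_i(f)=\sum_j\int b_{ij}M_*f_i'f_{j*}'d\omega dv_*$ are nonnegative, and $\sum_i\mathcal G_i(f)=\nu$ by \eqref{1.exch}. Hence the right-hand side of
$$
 f(t,x,v)=e^{-\nu t/\eps^2}\bm c^0\Big(x-\frac{tv}\eps\Big)+\frac1{\eps^2}\int_0^te^{-\nu(t-s)/\eps^2}\mathcal G(f)\Big(s,x-\frac{(t-s)v}\eps,v\Big)ds
$$
maps simplex-valued functions to simplex-valued functions. It is a contraction in $L^\infty$ on time intervals of a length depending only on $\eps$ and $\nu$. We obtain a unique global solution in this class, and it satisfies $F_\Sigma=M$.

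Properties (S1), (S2), and (S5) are immediate. If $c_i^0\ge\alpha>0$, then $f_i\ge\alpha e^{-\nu t/\eps^2}$, and (S3) follows from the usual computation. For general data, it follows by uniform approximation of $\bm c^0$ and Fatou's lemma. By Theorem \ref{thm.closed}, these solutions converge, along subsequences and for all times, to weak solutions of \eqref{1.ms} with the given coefficients and the initial datum $\bm c^0$.

\appendix
\section{Entropy bounds with velocity weights}\label{app}

Let $M$ be the Maxwellian with mass $m$, and let $\av\cdot$ be the corresponding average. For a function $f(v)\ge0$ and a number $c>0$, set $e=f\log(f/c)-f+c$.

\begin{lemma}\label{lem.app}
It holds that $(\sqrt f-\sqrt c)^2\le e$. For $R\ge1$ and $0<\eps\le1/2$, with $C$ depending only on $m$,
\begin{align}
 \int_{|v|>R}\varpi^2(f+c)Mdv&\le C\av e+Cce^{-mR^2/8},\label{a.tail}\\
 \av{\varpi^2(\sqrt f-\sqrt c)^2}&\le C|\log\eps|\av e+C\eps^2c.\label{a.w}
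\end{align}
\end{lemma}

\begin{proof}
The inequality $\log s\le s-1$ with $s=\sqrt{c/f}$ gives $f\log(f/c)\ge2f-2\sqrt{cf}$, which is the first statement. Young's inequality states that $af\le e+c(\exp(a)-1)$. We take $a=m|v|^2/4$ and integrate against $M$ over $|v|>R$ to obtain \eqref{a.tail}. For \eqref{a.w}, choose $R^2=1+16|\log\eps|/m$. We use the first statement for $|v|\le R$, and we use $(\sqrt f-\sqrt c)^2\le f+c$ together with \eqref{a.tail} for $|v|>R$.
\end{proof}

\end{document}
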